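\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bE}{\mathbb{E}}\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\ind}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Limit theorems for a random walk on the planar exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study a random walk on $\bZ^2$ driven by the symmetric simple exclusion process in equilibrium, with one step distribution on particles and another on holes. For every density and every rate of the environment, the position at time $n$ is within $\sqrt n(\log n)^K$ of a deterministic linear motion, in every $L^p$. Divided by its standard deviation, the centred path is asymptotically Brownian. We make no perturbative or ballisticity assumption, so the case of zero speed is included. The speed is Lipschitz continuous in the parameters up to a logarithmic factor.
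\end{abstract}

\noindent{\bf Keywords:} dynamic random environment, exclusion process, zero speed, invariance principle, revealment.

\noindent{\bf AMS classification:} 60K37 (Primary), 60K35, 60F17 (Secondary)

\section{Introduction}

How much mixing must a dynamic environment have in order to make a walker Brownian? Redig and V\"ollering \cite{RV} obtain a law of large numbers and a central limit theorem for environments which can be coupled, uniformly in the initial configurations, at a rate integrable against $t^d$. An environment with a conserved density satisfies no condition of this kind. The standard example is the symmetric exclusion process, and it has become the test case for slow mixing.

The known limit theorems for this example mostly rely on the walker outrunning the particles. In dimension one this is the situation of \cite{AdSV,HuSi,HKT,CKR}. When the local drifts cancel and the speed is zero, the walker keeps meeting the same particles. Predictions for its fluctuations then disagree \cite{Hu}, and any bound on them is listed as an open problem in \cite{CKR}. A polynomial lower bound is proved in \cite{BHKT}, for weakly coupled walks in environments that mix faster. In higher dimensions there are results for fast stirring \cite{SaSi} and, for the related Poisson field of independent walks, at high density \cite{BHSST}. For that field, Bethuelsen and V\"ollering \cite{BV} treat all densities: they prove a law of large numbers for $d\ge5$ and a central limit theorem for $d\ge9$.

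This paper treats the exclusion process in the plane. Here the correlations seen by a diffusive walker decay like $1/t$, so they just fail to be summable. For all values of the parameters we prove that
\[
c\,n\le \bE|X_n-vn|^2\le C\,n(\log n)^{2K}
\]
(Theorem \ref{thm:bound}), that the rescaled path is asymptotically Brownian (Theorem \ref{thm:clt}), and that $v$ is almost Lipschitz in the density and the jump probabilities (Theorem \ref{thm:speed}). In particular the fluctuation exponent is $1/2$, also at zero speed. We do not decide whether a logarithmic correction is really present, and the one-dimensional problem remains open.

The idea is that a walker which spreads quickly sees only a small fraction of the particles around it, and so does a walker which is confined on many scales. In both cases its future depends little on the current configuration. We make this precise with the revealment inequality of Schramm and Steif \cite{SS}, together with a bound on the high Fourier levels which comes from the stirring. (See \cite{BGS} for the Fourier analysis of exclusion dynamics.) The position from which the future starts is itself correlated with the environment. To handle this we use the monotone representation of two-valued walks due to Holmes and Salisbury \cite{HS14,HS26}. The moment estimate adapts Hoffmann-J\o rgensen's inequality, and the renormalisation in Lemma \ref{lem:old} is of the type used in \cite{dS,BHT}.

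Section \ref{sec:model} describes the model. Section \ref{sec:ind} contains the main estimate, Theorem \ref{thm:main}, on the independence of increments. The fluctuation bound and the continuity of the speed follow in Section \ref{sec:lln}, and the central limit theorem in Section \ref{sec:clt}. The Appendix collects four general tools.

\section{The model}\label{sec:model}

\subsection{Environment}
Each edge of $\bZ^2$ carries a Poisson clock of rate $\gamma>0$. Each site holds a \emph{label}, and when a clock rings the labels at the two ends of its edge are exchanged. The labels have i.i.d.\ \emph{colours} in $\{0,1\}$ with mean $\rho\in(0,1)$, independent of the clocks. The colour $\eta_t(x)$ of the label at $x$ at time $t\in\bR$ is the stationary exclusion process. Its marginal is the Bernoulli measure $\nu$. A single label performs a simple random walk, with kernel $P_t$. We write $\theta_{-x}\eta(y)=\eta(y+x)$.

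\subsection{The random walker and assumptions on its steps}
Let $p_0,p_1$ be finitely supported probability measures on $\bZ^2$ with means $d_0,d_1$. Let $\alpha:\{0,1\}^{\bZ^2}\to[0,1]$ depend on the coordinates in a finite non-empty set $\Lambda$. The walker starts at $X_0=0$. Given the environment and $X_0,\dots,X_n$, its next step has law
\[
(1-\alpha(\theta_{-X_n}\eta_n))\,p_0+\alpha(\theta_{-X_n}\eta_n)\,p_1 .
\]
The measure $\bP$ averages over environment and walker. Two assumptions are in force throughout.

\medskip\noindent{\bf Assumption 1.} \emph{There is $\kappa>0$ with $\kappa\le\alpha\le1-\kappa$.}

\smallskip\noindent{\bf Assumption 2.} \emph{The vector $u=d_1-d_0$ is not zero, and no line parallel to $u$ contains the supports of both $p_0$ and $p_1$.}

\medskip\noindent
(If $u=0$, then $X_n-nd_0$ is a martingale.) Examples include:
\begin{itemize}
\item The usual walk on the exclusion process, with step law $p_\bullet$ on particles and $p_\circ$ on holes. Here the two laws have the same finite support, not contained in a line, and different means. For small $\epsilon>0$ take
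\[
p_0=p_\circ-\epsilon(p_\bullet-p_\circ),\qquad p_1=p_\bullet+\epsilon(p_\bullet-p_\circ),\qquad \alpha(\eta)=\frac{\epsilon+\eta(0)}{1+2\epsilon}.
\]
If $p_\bullet(x)=p_\circ(-x)$ and $\rho=1/2$, the speed is zero by symmetry.
\item Elliptic nearest-neighbour walks whose vertical jump probabilities are constant and whose horizontal bias is an arbitrary local function.
\end{itemize}
Fix a unit vector $e\perp u$ and put $\beta=e\cdot d_0=e\cdot d_1$. The positive constants $C,c,a$ may change from line to line. They depend on $\gamma,\kappa,\Lambda,p_0,p_1$, locally uniformly on $\rho$, and on the moment order and the direction $\ell$ under discussion.

\subsection{The monotone flow}
We use the construction of \cite{HS14,HS26}. Let $S^0,S^1$ be independent two-sided random walks with steps $p_0,p_1$ and $S^0_0=S^1_0=0$. The increment from $i-1$ to $i$ is step number $i$. Let $U_z$, $z\in\bZ^2$, be independent uniform variables on $[0,1]$. A point $z=(i,j)$ has \emph{time} $\tau(z)=i+j$, \emph{height} $j(z)=j$ and \emph{position} $\Gamma(z)=S^0_i+S^1_j$. Draw an arrow from $z$ to $z+(0,1)$ if
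\[
U_z\le\alpha(\theta_{-\Gamma(z)}\eta_{\tau(z)}),
\]
and to $z+(1,0)$ otherwise. The labels in $\Gamma(z)+\Lambda$ at time $\tau(z)$ are said to be \emph{read} at $z$.

Let $Z^z_m$ be the path which follows the arrows from $z$, and $N^z_m$ the height it has gained after $m$ steps. We omit the superscript when $z=0$. Each move uses a new step of $S^0$ or $S^1$, so $X_n=\Gamma(Z_n)$ is our walker. The flow has three properties.
\begin{itemize}
\item[(F1)] The joint law of the arrows and of the differences of $\Gamma$ is invariant under translations of $\bZ^2$. Indeed, $\Gamma$ is independent of the stationary field $\eta$.
\item[(F2)] Paths started at the same time keep the order of their heights. Their difference changes by at most one per step, and they coalesce when they meet.
\item[(F3)] By Assumption 1, $N_{s+m}-N_s\in[\kappa m/2,(1-\kappa/2)m]$ with probability at least $1-2e^{-\kappa m/8}$.
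\end{itemize}
Moreover
\begin{equation}\label{eq:dec}
X_n=nd_0+N_nu+M_n,
\end{equation}
where $M$ is a martingale with bounded increments. Let $\Sigma_n$ be the covariance matrix of $X_n$, and put
\[
s_n^2=\operatorname{tr}\Sigma_n,\qquad v_n=\bE X_n/n .
\]
Since $e\cdot X_n=\beta n+e\cdot M_n$, the two assumptions give
\begin{equation}\label{eq:lower}
s_n^2\ge cn .
\end{equation}
Finally, $R_n$ is the expected number of distinct labels read by the walker in its first $n$ steps. Thus $1\le R_n\le|\Lambda|n$.

\section{Asymptotic independence of the increments}\label{sec:ind}

\subsection{Statement of the main theorem}
Let $C_0\ge1$ bound the length of a step. A pair $(n,b)$ is called a \emph{scale} if
\[
\sqrt n\le b\le C_0n\qquad\text{and}\qquad s_m\le b_m:=b\,(m/n)^{1/3}\quad\text{for all }m\le n .
\]
Note that $b_m\ge\sqrt m$. Given a scale, put $\mu=\bE N_n/n\in[\kappa,1-\kappa]$ and
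\[
\xi_m=N_m-\mu m,\qquad Y_m=X_m-mv_n=\xi_mu+M_m .
\]
The small parameter is
\begin{equation}\label{eq:rho}
\varrho=\varrho(n,b)=\min\Big\{\frac{\sqrt n}{b},\ \frac{R_n}{n},\ \frac{b^2}{n}\big(\sqrt n\,|v_n|\big)^{-1/2}\Big\}\in[c/n,1].
\end{equation}
The three terms are small when the walker is superdiffusive, when it rereads most labels, and when it is ballistic, respectively.

\begin{theorem}\label{thm:main}
Let $(n,b)$ be a scale, $t+m\le n$, and $\ell$ a unit vector with $\ell\cdot u>0$. Let $W\in[0,1]$ be a function of $(Z_s,X_s)_{s\le t}$, and let $f:\bR\to[0,1]$ be non-decreasing and $1$-Lipschitz. Then
\[
\Big|\bE\Big[Wf\Big(\frac{\ell\cdot(Y_{t+m}-Y_t)}{b}\Big)\Big]-\bE W\;\bE f\Big(\frac{\ell\cdot Y_m}{b}\Big)\Big|\le C\varrho^a .
\]
\end{theorem}

This is complemented by moment bounds, which do not need $\varrho$ to be small.

\begin{proposition}\label{prop:mom}
Let $(n,b)$ be a scale, $p\ge1$ and $s+m\le n$. Then
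\[
\|Y_m\|_p\le Cb_m,\qquad \|Y_{s+m}-Y_s\|_p\le Cb\,(m/n)^{1/4},\qquad\Big\|\max_{m\le n}|Y_m|\Big\|_p\le Cb .
\]
The same bounds hold for $\xi$.
\end{proposition}

\begin{corollary}\label{cor:add}
Let $(n,b)$ be a scale and $t+m\le n$. Then
\[
|\bE X_{t+m}-\bE X_t-\bE X_m|\le Cb\varrho^a,\qquad\|\Sigma_{t+m}-\Sigma_t-\Sigma_m\|\le Cb^2\varrho^a .
\]
\end{corollary}

\begin{proof}
The variables $x=\ell\cdot Y_t/b$, $y=\ell\cdot(Y_{t+m}-Y_t)/b$ and $y'=\ell\cdot Y_m/b$ have bounded fourth moments. Truncate them at $\pm A$. Apply Theorem \ref{thm:main} to affine images of the truncation and of the squares of its positive and negative parts. This gives
\[
|\operatorname{Cov}(x,y)|+|\bE y-\bE y'|+|\bE y^2-\bE y'^2|\le C(A^2\varrho^a+A^{-2}).
\]
Take $A=\varrho^{-a/4}$. Three directions $\ell$ determine a vector and a symmetric matrix.
\end{proof}

\subsection{Decoupling}
Points are ordered coordinatewise. Fix $z\le z'$ and integers $t$ and $G,m\ge1$ with $\tau(z')=t+G$.
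\begin{itemize}
\item A \emph{past variable} is a function of the arrows at the points $y\le z$ with $\tau(y)<t$, and of the steps of $S^0,S^1$ with numbers up to the respective coordinates of $z$.
\item A \emph{future variable} is a function of the arrows and of $\Gamma(y)-\Gamma(z')$ on the triangle $\{y\ge z':\tau(y)\le\tau(z')+m\}$.
\end{itemize}
By (F1) we always translate $z$ to $0$. The Fourier weights $w_l(V)$ of $V\in L^2(\nu)$ are defined in the Appendix.

\begin{lemma}\label{lem:dec}
Let $F\in[0,1]$ be a future variable.
\begin{itemize}
\item[a)] Let $\beta=0$. The conditional expectation of $F$ given $\eta_t$ and all past variables is a function $V(\eta_t)$. For $k\ge1$ it satisfies $\sum_{l\ge k}w_l(V)\le\epsilon_k\bE F^2$, where
\begin{align}
\epsilon_k&\le C(1+m/G)^Ck^{-a},\label{eq:e1}\\
\epsilon_k&\le e^{-k}+Ce^{-c\sqrt{G/m}}\qquad\text{if }G\ge Cm.\label{eq:e2}
\end{align}
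\item[b)] Let $\beta\ne0$, and let $W\in[0,1]$ be a past variable. If $W$ and $F$ involve only points within distance $Cn$ of $z$, and $G\le n$, then $|\operatorname{Cov}(W,F)|\le Cn^2e^{-cG^2/n}$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $\omega$ consist of the clocks after time $t$, the steps with positive numbers, and the $U_y$ with $\tau(y)\ge t$. It is independent of $\eta_t$ and the past variables, and $F=F(\eta_t,\omega)$. This proves the first assertion.

Let $\cW$ be the set of sites whose label at time $t$ is read at some point of the triangle. This set is a function of $\omega$, and $F(\cdot,\omega)$ depends only on the coordinates in $\cW$. By Cauchy--Schwarz,
\[
\widehat V(S)^2=\big(\bE[\widehat{F(\cdot,\omega)}(S)\ind_{S\subset\cW}]\big)^2\le\bP(S\subset\cW)\,\bE\big[\widehat{F(\cdot,\omega)}(S)^2\big].
\]
So we may take $\epsilon_k=\sup_{|S|\ge k}\bP(S\subset\cW)$.

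Condition on $S^0,S^1$. Let $\pi_s(x)$ be the probability that the label at $x$ at the integer time $s$ is read in the triangle at time $s$ or later. Then $\pi_s=1$ on the sites read at time $s$, and $\pi_s=P_1\pi_{s+1}$ elsewhere. Backward induction on $s$ and Lemma \ref{lem:lig} give
\[
\bP(S\subset\cW\mid S^0,S^1)\le\prod_{x\in S}\pi_t(x)\le\bar\pi^{|S|},\qquad\bar\pi=\sup_x\pi_t(x).
\]
Let $H_s$ be the maximum of $|e\cdot(\Gamma(y)-\Gamma(z'))|$ over $y\ge z'$ with $\tau(y)\le\tau(z')+s$. Since $\beta=0$, it is bounded by the running maxima up to time $s$ of two centred random walks with bounded steps. A label is read only if, for some $s\in[0,m]$, its $e$-coordinate at time $t+G+s$ is within $H_s+C$ of $x_0=e\cdot\Gamma(z')$.

For \eqref{eq:e2} put $r=G/m$. Outside an event of probability $Ce^{-c\sqrt r}$ we have $H_m\le r^{1/4}\sqrt m$. At time $t+G$, the $e$-coordinate of a label lies in a given interval of length $x$ with probability at most $C(1+x)/\sqrt G$. Its maximal displacement during the next $m$ units of time has mean at most $C\sqrt m$. Hence $\bar\pi\le Cr^{-1/4}$, which is at most $e^{-1}$ for large $r$.

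For \eqref{eq:e1} put $T_{-1}=0$ and $T_j=2^jG$ for $j\geq 0$. Let $J$ be minimal with $T_J\ge G+m$, and set $A_j=1+H_{T_j}/\sqrt{T_j}\le C\sqrt{T_j}$. By symmetry consider a label whose $e$-coordinate at time $t$ is at least $x_0$. For $0\le j\le J$, ask that during $[t+T_{j-1},t+T_j]$ this coordinate gains at least $C_1A_{j+1}\sqrt{T_j}$ and never falls by more than $\sqrt{T_j}$ below its initial value. If $C_1$ is large, the label then stays above $x_0+H_{T_j}+C$ throughout the $j$th interval, for each $j\ge1$. So it is never read.

To bound the probability of the $j$th requirement, cut its interval into $\lceil2C_1^2A_{j+1}^2\rceil$ equal pieces. Their length $T$ is at least $c$. On each piece, with probability at least $c$, the coordinate gains $\sqrt T$ without falling by more than $\sqrt T$. Therefore
\[
1-\bar\pi\ge\exp\Big(-C\sum_{j\le J+1}A_j^2\Big).
\]
Split the two random walks at the times $T_j$. This gives $A_j\le1+\sum_{i\le j}2^{(i-j)/2}A_i'$, where the $A_i'$ are independent and uniformly sub-Gaussian. Thus $\bE\exp(c\sum_jA_j^2)\le C^{J+1}$, and $\bP(1-\bar\pi<x)\le C^{J+1}x^{a}$. The choice $x=k^{-1/2}$ gives $\bE\bar\pi^k\le e^{-\sqrt k}+C^{J+1}k^{-a/2}$, which is \eqref{eq:e1}.

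b) We may assume that $G$ is large. Outside an event of probability $Cn^2e^{-cG^2/n}$, two things hold. First, $|e\cdot\Gamma(y)-\beta\tau(y)|\le|\beta|G/8$ at all points involved. Second, no label read at one of the past points moves by more than $|\beta|G/2$ within time $Cn$. Then no label is read both at a past and at a future point. This event is determined by the clocks and the steps, and on it $W$ and $F$ are conditionally independent given these. The conditional means of $W$ and $F$ are independent, because they depend on disjoint sets of clocks and steps.
\end{proof}

Let $\beta=0$, and let $E$ be a past event and $E'$ a future event, both of probability at most $p$. Use Lemma \ref{lem:hyp} for the levels below $k$ and Lemma \ref{lem:dec} for the others. We obtain
\begin{equation}\label{eq:rare}
\bP(E\cap E')\le\sqrt p\,\|V\|_2\le p\,\big(C^k\sqrt p+\epsilon_k\big)^{1/2}\qquad\text{for all }k\ge1 .
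\end{equation}

\subsection{Proof of Proposition \ref{prop:mom}}
By \eqref{eq:dec} and Burkholder's inequality it suffices to treat $\xi$.

\emph{Step 1: restarting.} For $q\ge2p$, an integer $h\ge1$ and real $x,y$, we claim that
\begin{equation}\label{eq:restart}
\|N_{s+m}-N_s-y\|_p\le h+C\|N_m-y\|_q\big(1+\|N_s-x\|_q/h\big)^{1/q}.
\end{equation}
Let $z_i$ have time $s$ and height $\lfloor x\rfloor+ih$, and let $I$ be the index with $j(z_I)\le N_s<j(z_{I+1})$. By (F2),
\[
|N_{s+m}-N_s-y|\le h+|N_m^{z_I}-y|+|N_m^{z_{I+1}}-y|.
\]
By (F1) and H\"older's inequality, the $p$th moment of each of the last two terms is at most $\|N_m-y\|_q^p\sum_i\bP(I=i)^{1-p/q}$. Put $A=1+\|N_s-x\|_q/h$, and group the $i$ into dyadic shells $|i|\approx2^kA$. The sum is then at most $C\sum_{k\ge0}(2^kA)^{p/q}2^{-k(q-p)}\le CA^{p/q}$. This proves \eqref{eq:restart}.

\emph{Step 2: second moments.} By \eqref{eq:dec}, $\|N_m-\bE N_m\|_2\le Cb_m$. Now \eqref{eq:restart} with $p=1$, $q=2$ and $h=\lceil b_{s+m}\rceil$ gives $|\bE N_{s+m}-\bE N_s-\bE N_m|\le Cb_{s+m}$. By Lemma \ref{lem:add}, $|\bE\xi_m|\le Cb_m$. Hence $\|\xi_m\|_2\le Cb_m$.

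\emph{Step 3: tails.} For $l\le n$ put $Q_l(\lambda)=\max_{m\le l}\bP(|\xi_m|\ge\lambda)$. We show that for $L\ge1$, $\lambda\ge3$ and $l\ge l_0(L)$,
\begin{equation}\label{eq:HJ}
Q_l(4\lambda)\le CL\Big[Q_{\lfloor l/L\rfloor}(\lambda)+\phi_L(Q_l(\lambda))\,Q_l(\lambda)+l^2e^{-cl/L^2}\Big].
\end{equation}
Here $\phi_L$ is increasing, $\phi_L(p)\to0$ as $p\to0$, and $C$ does not depend on $L$. Exchanging the two coordinates of the flow changes the sign of $\xi$, so it is enough to bound $\bP(\xi_m\ge4\lambda)$.

Put $g=\lfloor\kappa l/(8L)\rfloor$ and $G=\lceil2g/\kappa\rceil$, so that $g+G\le l/L$. We may assume $G\le m\le l$. For $i\ge0$ with $ig+G\le m$, let $z_i$ have time $ig$ and height $\lceil\mu ig+\lambda\rceil$, and let $E_i=\{\xi_{ig}\ge\lambda\}$. This is a past event for $z=z_i$ and $t=ig$: it says that the path reaches the height of $z_i$ before its first coordinate exceeds that of $z_i$.

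Suppose that $\xi_m\ge4\lambda$. If no $E_i$ occurs, the path passes below the last $z_i$. By (F2), the path from that point then deviates from slope $\mu$ by at least $\lambda$ at time $m$, after fewer than $g+G$ steps. This has probability at most $Q_{\lfloor l/L\rfloor}(\lambda)$.

Otherwise let $i\ge1$ be the first index for which $E_i$ occurs. The path passes below $z_{i-1}$. By (F3), outside an event of probability $Q_{\lfloor l/L\rfloor}(\lambda)+2e^{-\kappa G/8}$ for each $i$,
\[
N^{z_{i-1}}_{g+G}\le\min\{G,\ \mu(g+G)+\lambda\}.
\]
In that case the path passes weakly below the point $z_i'\ge z_i$ with time $ig+G$ and height $j(z_i)+\min\{G,\lceil\mu G+\lambda\rceil+1\}$. This height is at most $\mu(ig+G)+2\lambda+3$. So the future event
\[
E_i'=\big\{N^{z_i'}_{m-ig-G}-\mu(m-ig-G)\ge\lambda\big\}
\]
occurs. Both $E_i$ and $E_i'$ have probability at most $Q_l(\lambda)$. Bound $\bP(E_i\cap E_i')$ by \eqref{eq:rare} and \eqref{eq:e1} if $\beta=0$, and by Lemma \ref{lem:dec} b) if $\beta\neq0$. There are at most $CL$ indices $i$, so \eqref{eq:HJ} follows.

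Fix $q\ge6$ and let $K_l=\sup_\lambda(\lambda/b_l)^qQ_l(\lambda)\le l^q$. By Step 2, $Q_l(\lambda)\le C/A^2$ for $\lambda\ge Ab_l$. Also $Q_l(\lambda)=0$ for $\lambda>l$. Hence \eqref{eq:HJ} gives, for $A\ge3$,
\[
K_l\le(4A)^q+C4^qL\big[L^{-q/3}K_{\lfloor l/L\rfloor}+\phi_L(C/A^2)K_l\big]+C(L,q).
\]
Choose first $L$ and then $A$ so that the two coefficients are at most $1/4$. By induction $K_l\le C$. Since $q$ is arbitrary, $\|\xi_m\|_p\le Cb_m$ for every $p$.

\emph{Step 4.} Apply \eqref{eq:restart} with $x=\mu s$, $y=\mu m$, $h=\lceil b_m\rceil$ and $q\ge\max\{4,2p\}$. This gives the bound on the increments. The bound on the maximum follows from it by dyadic chaining, with $p>4$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
We may assume that $n$ is large and $\varrho$ is small. Let $\delta\ge n^{-1/10}$ be small, to be chosen at the end, and put
\[
G=\lceil\delta n\rceil,\qquad h=\lceil\delta^2b\rceil\le\kappa G/4,\qquad r=\delta^{1/8}b .
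\]
If $m\le2G$, the left-hand side in the theorem is at most $C\delta^{1/4}$ by Proposition \ref{prop:mom}. So let $m>2G$.

\emph{Step 1: comparison with paths from fixed points.} Put $j_i=\lfloor\mu t\rfloor+ih$, and let $I$ be the index with $j_I\le N_t<j_I+h$. Then $W\ind_{I=i}$ is a past variable for time $t$ and the point $z_i=(t-j_i,\,j_i+h)$. Let $\zeta$ be uniform on $\{0,\dots,h-1\}$ and independent of everything else. Let $z_i^\pm$ have time $t+G$ and height $j_i+g^\pm+\zeta$, where
\[
g^+=\min\{\lceil\mu G+r\rceil+h,\ G-h\},\qquad g^-=\max\{\lfloor\mu G-r\rfloor-h,\ h\}.
\]
Both points satisfy $z_i^\pm\ge z_i$. Outside an event of probability $C\delta^{1/8}$, the following hold.
\begin{itemize}
\item We have $|I|\le\delta^{-3}$, and $|\xi_{t+G}-\xi_t|$ and $|Y_{t+G}-Y_t|$ are at most $r$. This follows from Proposition \ref{prop:mom}.
\item We have $2h\le N_{t+G}-N_t\le G-2h$, by (F3).
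\item We have $\ell\cdot\Gamma(y)\le\ell\cdot\Gamma(y')+r$ for all $y,y'\ge0$ of time $t+m$ with $j(y)\le j(y')$. Indeed, along this diagonal $\ell\cdot\Gamma$ is a random walk with bounded steps and drift $\ell\cdot u>0$.
\end{itemize}
By the first two items, $Z_{t+G}$ lies between $z_I^-$ and $z_I^+$, at distance at most $Cr$ from both. Define
\[
F_i^\pm=f\Big(b^{-1}\ell\cdot\big[\Gamma(Z^{z_i^\pm}_{m-G})-\Gamma(z_i^\pm)-(m-G)v_n\big]\Big).
\]
By (F2) and the third item,
\[
F_I^--C\delta^{1/8}\le f\big(\ell\cdot(Y_{t+m}-Y_t)/b\big)\le F_I^++C\delta^{1/8}.
\]
By (F1) and Proposition \ref{prop:mom}, $\bE F_i^\pm=\bE f(\ell\cdot Y_m/b)+O(\delta^{1/4})$. So the left-hand side in the theorem is at most
\begin{equation}\label{eq:red}
C\delta^{1/8}+C\delta^{-3}\max_{i,\pm}|\operatorname{Cov}(W\ind_{I=i},F_i^\pm)|.
\end{equation}
If $\beta\ne0$, the covariances are at most $Cn^2e^{-c\delta^2n}$ by Lemma \ref{lem:dec} b), and the second term is at most $C\delta$. So let $\beta=0$. Fix $i$ and a sign, write $z'=z_i^\pm$, and translate $z_i$ to $0$. The covariance is at most $(\sum_{l\ge1}w_l(V))^{1/2}$, where $V(\eta_t)=\bE[F_i^\pm\mid\eta_t]$.

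\emph{Step 2: revealment.} Given $\omega$ and $\zeta$, we can compute $F_i^\pm$ by following the path from $z'$ and querying the colours of the labels it reads. Let $J$ be the set of sites which these labels occupy at time $t$. We claim that
\begin{equation}\label{eq:rev}
\sup_x\bP(x\in J)\le C\delta^{-3}\varrho .
\end{equation}
Let $J_0$ be the set of sites which the same labels occupy at time $t+G$, measured from $\Gamma(z')$. The measure $\nu$ is invariant under permutations. Therefore $J_0$ is independent of $\zeta$, of $\Gamma(z')$, and of the clocks in $(t,t+G]$. It is distributed as the set of initial sites of the labels read by $X$ in $m-G$ steps. Put $\varphi(x)=(1+|x|^2/n)^{-1}$. The heat kernel bound $P_G(0,x)\le CG^{-1}(1+|x|^2/G)^{-1}$ gives
\[
\bP(x\in J)\le\frac{C}{\delta n}\,\bE\sum_{y\in J_0}\varphi(\Gamma(z')+y-x).
\]
We estimate the expectation in three ways, one for each term in \eqref{eq:rho}.

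First, it is at most $R_n$.

Second, given $\zeta$, the vector $\Gamma(z')$ has variance at most $Cn$, and its mean is a constant plus $\zeta u$. Since $\varphi(x+y)\le2\varphi(x)(1+|y|^2/n)$, we get
\[
\sup_y\bE\varphi(\Gamma(z')+y)\le\frac Ch\sup_y\sum_{k\in\bZ}\varphi(y+ku)\le\frac{C\sqrt n}{h}.
\]
As $|J_0|\le|\Lambda|n$, the expectation is at most $Cn\delta^{-2}\sqrt n/b$.

Third, suppose $A^4:=\sqrt n|v_n|\ge1$; otherwise the third term of \eqref{eq:rho} exceeds $1$. Fix $x'$ and consider $\sum_{y\in J_0}\varphi(y-x')$. The sites outside the ball $B(x',A\sqrt n)$ contribute at most $Cn/A^2$. The expected number of labels in the ball which move by more than $A^2\sqrt n$ before time $n$ is at most $Cn/A^2$. The other labels in the ball can be read only at times $s$ with $|X_s-x'|\le CA^2\sqrt n$. Since $\|Y_s\|_2\le Cb$, the expected number of such times is at most $CA^2\sqrt n/|v_n|+Cb^2/A^4$. The total is at most $Cb^2/A^2$. This proves \eqref{eq:rev}.

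\emph{Step 3.} Use Lemma \ref{lem:SS} and \eqref{eq:rev} for the levels below $k$. For the other levels use \eqref{eq:e1}, averaged over $\zeta$. Then
\[
\sum_{l\ge1}w_l(V)\le C\delta^{-C}(k^2\varrho+k^{-a}).
\]
Take $k=\lceil\varrho^{-1/4}\rceil$, and let $\delta$ be a sufficiently small fixed power of $\varrho$. This choice is allowed because $\varrho\ge c/n$. It makes \eqref{eq:red} at most $C\varrho^a$. \qed

\section{Law of Large Numbers and size of the fluctuations}\label{sec:lln}

\subsection{The walk is diffusive up to logarithms}
\begin{theorem}\label{thm:bound}
There are $v\in\bR^2$ and $K<\infty$ such that, for all $p\ge2$ and $n\ge2$,
\[
c\sqrt n\le\|X_n-vn\|_p\le C_p\sqrt n\,(\log n)^K .
\]
In particular, $|X_n-vn|=o(n^{1/2+\epsilon})$ almost surely for every $\epsilon>0$.
\end{theorem}

\begin{proof}
The lower bound is \eqref{eq:lower}. Let $D_n=\max\{1,\max_{m\le n}s_m^2/m\}$. Then $(n,\sqrt{nD_n})$ is a scale, and $\varrho\le D_n^{-1/2}$. Corollary \ref{cor:add} gives, for some $a\in(0,1)$,
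\[
s_n^2\le s_{\lfloor n/2\rfloor}^2+s_{\lceil n/2\rceil}^2+CnD_n^{1-a}.
\]
Apply this for all $m\le n$ in place of $n$. Since $D$ is non-decreasing, we find $D_n\le D_{\lceil n/2\rceil}+CD_n^{1-a}$. Multiplying by $D_n^{a-1}$ gives
\[
D_n^a\le D_{\lceil n/2\rceil}^a+C .
\]
Hence $D_n\le C(\log n)^{2K}$ with $K=1/(2a)$.

By Proposition \ref{prop:mom}, $\|X_n-nv_n\|_p\le C\sqrt{nD_n}$, and $|v_m-v_n|\le C\sqrt{D_n/n}$ for $n/2\le m\le n$. Summing over dyadic times shows that $v_n$ converges to some $v$, with $|v_n-v|\le Cn^{-1/2}(\log n)^K$. The almost sure statement follows from the Borel--Cantelli lemma.
\end{proof}

\subsection{Continuity in the density and the jump probabilities}
\begin{theorem}\label{thm:speed}
Fix $\gamma,\kappa,\Lambda,p_0,p_1$ and a compact set of densities in $(0,1)$. If $\epsilon=|\rho-\rho'|+\|\alpha-\alpha'\|_\infty\in(0,1/2]$, then
\[
|v(\rho,\alpha)-v(\rho',\alpha')|\le C\epsilon\,(\log(1/\epsilon))^K .
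\]
\end{theorem}

\begin{proof}
We may assume that $\epsilon$ is small. Given the clocks and $S^0,S^1$, each move of the walker involves at most $|\Lambda|$ new colours and one Bernoulli choice. So the two laws of $X_n$ have relative entropy at most $Cn\epsilon^2$. For $n=\lfloor c\epsilon^{-2}\rfloor$ their total variation distance is at most $1/2$. By Theorem \ref{thm:bound}, each law gives mass $9/10$ to a ball of radius $C\sqrt n(\log n)^K$ around $n$ times its speed. These two balls must intersect.
\end{proof}

\section{Central Limit Theorem}\label{sec:clt}

\begin{theorem}\label{thm:clt}
The sequence $s_n^2/n$ is slowly varying. Along every sequence of integers $n\to\infty$ on which $\Sigma_n/s_n^2$ converges to a matrix $\Sigma$, the process
\[
\Big(\frac{X_{\lfloor nx\rfloor}-vnx}{s_n}\Big)_{0\le x\le1}
\]
converges in law to Brownian motion with covariance matrix $\Sigma$.
\end{theorem}

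The matrices $\Sigma_n/s_n^2$ have trace one. So the law of this process is at distance $o(1)$ from that of Brownian motion with covariance $\Sigma_n/s_n^2$, along the full sequence.

We need $\varrho$ to tend to zero. The case which Section \ref{sec:lln} does not cover is a walker that is diffusive and has no speed on infinitely many scales. We show that such a walker satisfies $R_n=o(n)$.

\subsection{Increments along a long path}
Proposition \ref{prop:mom} concerns a walker which starts in equilibrium. A walker which has run for a long time might have found atypical parts of the environment. On average this does not affect the size of its increments.

\begin{lemma}\label{lem:old}
Let $\beta=0$ and let $(m,b)$ be a scale. Then, with $C$ independent of $(m,b)$,
\[
\limsup_{n\to\infty}\frac1n\sum_{s<n}\bE\max_{r\le m}|X_{sm+r}-X_{sm}-rv_m|\le Cb .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dec} we may replace $X_r-rv_m$ by $\xi_r=N_r-\mu r$, where $\mu=\bE N_m/m$. For a \emph{node} $(s,k)\in\bZ^2$, let $z(s,k)$ have time $sm$ and height $\lfloor\mu sm\rfloor+k\lceil b\rceil$. Put
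\[
Q(s,k)=1+b^{-1}\max_{k'\in\{k,k+1\}}\max_{r\le m}|N_r^{z(s,k')}-\mu r|\le Cm .
\]
By Proposition \ref{prop:mom}, every moment of $Q(s,k)$ is bounded uniformly. Let $k_s$ be the index with $j(z(s,k_s))\le N_{sm}<j(z(s,k_s+1))$, and write $Q_s=Q(s,k_s)$. By (F2), the $s$th maximum is at most $CbQ_s$, and $|k_{s+1}-k_s|\le CQ_s$. So it suffices to show that $T=\sum_{s<n}Q_s$ satisfies $\limsup\bE T/n\le C$.

Call $s$ \emph{regular} if both coordinates of $Z_{s'm}-Z_{sm}$ are at least $\kappa(s'-s)m/2$ for all $s'>s$. By (F3), the number $T'$ of irregular $s<n$ has mean at most $Cne^{-\kappa m/8}$.

By \eqref{eq:rare} and \eqref{eq:e2}, with $k$ a small multiple of $\log(1/p)$, there is $a_0\in(0,1]$ with the following property. If the gap is at least $r\ge C$ times the size of the future triangle, then
\begin{equation}\label{eq:two}
\bP(E\cap E')\le Cp^{1+a_0}+Ce^{-c\sqrt r}.
\end{equation}
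Fix a power of two $\lambda\ge\lambda_0$, where $\lambda_0$ is a large power of two independent of $(m,b)$. Put
\[
r_0=\lambda^4,\qquad r_{l+1}=\lfloor r_l^{1+a_0/2}\rfloor,\qquad L_0=1,\qquad L_{l+1}=r_lL_l .
\]
Tile the nodes by nested square \emph{boxes}, of side $L_l$ at level $l$. To a box associate the smallest rectangle which contains all paths of $m$ steps started between $z(s,k)$ and $z(s,k+1)$, for its nodes $(s,k)$. The sides of this rectangle are at most $C_1L_lm$. Two boxes of level $l$ are \emph{separated} if the rectangle of one lies beyond that of the other by at least $4C_1\sqrt{r_l}L_lm$ in both coordinates. A node is \emph{bad} if $Q(s,k)>\lambda$. A box of level $l+1$ is \emph{bad} if it contains two separated bad boxes of level $l$.

Let $q_l$ be the supremum of the probabilities that a box of level $l$ is bad. By \eqref{eq:two},
\[
q_{l+1}\le Cr_l^4\big(q_l^{1+a_0}+e^{-cr_l^{1/4}}\big).
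\]
The moment bounds give $q_0\le r_0^{-10/a_0}$ if $\lambda_0$ is large. By induction, $q_l\le r_l^{-10/a_0}$ for all $l$.

Let $l^*$ be maximal with $L_{l^*}\le n$. The nodes $(s,k_s)$, $s<n$, lie in a deterministic family of at most $Cmr_{l^*}^2$ boxes of level $l^*$. With probability tending to one as $n\to\infty$, none of these is bad. This holds simultaneously for the finitely many $\lambda\le Cm$. We work on that event.

If $Q_s>\lambda$, there is $l<l^*$ such that the box of level $l$ around $(s,k_s)$ is bad and the box of level $l+1$ is not. For a given box of level $l+1$ which is not bad, the regular $s$ of this kind lie in an interval of length $C\sqrt{r_l}L_l$. Otherwise it would contain two separated bad boxes. The sequence $(s,k_s)$ has total variation at most $CT$, so it visits at most $CT/L_{l+1}$ boxes of level $l+1$. Therefore
\[
\#\{s<n\text{ regular}:Q_s>\lambda\}\le CT\sum_lr_l^{-1/2}\le CT\lambda^{-2}.
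\]
Summing over $\lambda$ gives $T\le\lambda_0n+CT/\lambda_0+CmT'$. For large $\lambda_0$ the middle term is at most $T/2$. Off our event, $T\le Cmn$. Taking expectations completes the proof.
\end{proof}

\subsection{The number of labels read}
\begin{lemma}\label{lem:range}
Suppose that for some $A$ there are scales $(m,b)$ with $m$ arbitrarily large, $b\le A\sqrt m$ and $|v_m|\le A/\sqrt m$. Then $R_n=o(n)$.
\end{lemma}

\begin{proof}
Since $|v_m|\ge|\beta|$, we have $\beta=0$. The walker makes $|\Lambda|$ readings per step. A reading is a \emph{discovery} if its label has not been read before. Otherwise its \emph{age} is the time since that label was last read.

Suppose that $R_n\ge\epsilon n$ along a sequence of $n$, and put $L=\lceil20|\Lambda|/\epsilon\rceil$. Take a large $m$ as in the hypothesis and put $w=\lfloor m/L\rfloor$. We show that, for all large $n$ in the sequence, the expected number of readings before time $n$ with age in $[w,m]$ is at least $c'n$, where $c'>0$ does not depend on $m$. This is a contradiction, because we can choose more than $|\Lambda|/c'$ values of $m$ with disjoint intervals $[w,m]$. The constants below depend on $\epsilon$ and $A$, but not on $m$ or $n$.

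Choose a window $[sm,(s+1)m)$ uniformly among those in $[0,n)$, independently of everything else. With probability at least $\epsilon/(3|\Lambda|)$ it contains at least $\epsilon m/2$ discoveries. Cut it into $L$ blocks of length $w$ and a remainder. Call a block \emph{rich} if it contains at least $\epsilon w/4$ discoveries. A window with $\epsilon m/2$ discoveries has at least four rich blocks. Together with Lemma \ref{lem:old}, this gives constants $A_1,c_1$ and indices $i$ and $i'\ge i+3$ for which the event
\[
E=\{\text{blocks $i$ and $i'$ are rich, and $X$ has diameter at most $A_1\sqrt m$ in the window}\}
\]
has probability at least $c_1$. Let $\cA$ and $\cB$ be the sets of labels discovered in blocks $i$ and $i'$. Let $t_0$ be the end of block $i$, and $t_1=t_0+w$. We now remove from $E$ three events, each of probability at most $c_1/6$.

(i) The colours of successively discovered labels are i.i.d. After its discovery a label performs a random walk independent of the past. So the expected number of labels of $\cA$ which are farther than $r\sqrt m$ from their place of discovery at time $t_0$ is at most $Cm/r^2$. Hence, for suitable $c_2$ and $A_2$, we may assume the event $E_0$ that at time $t_0$ the ball $B(X_{t_0},A_2\sqrt m)$ contains at least $c_2m$ labels of $\cA$ of each colour.

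(ii) Consider the labels outside $B(X_{t_1},r\sqrt m)$ at time $t_1$ which come within $2A_1\sqrt m$ of $X_{t_1}$ during the next $m$ units of time. Their expected number, divided by $m$, tends to zero as $r\to\infty$, uniformly in $m$. So, for suitable $A_3$, we may assume that at time $t_1$ the ball $B=B(X_{t_0},A_3\sqrt m)$ contains at least $\epsilon w/8$ labels of $\cB$.

(iii) Tile $\bZ^2$ by squares of side $D$. A square is \emph{silent} if no edge touching it rings during $(t_1,t_1+D^{-3}]$. It is \emph{good} if it is silent and at time $t_1$ contains labels of $\cA$ of both colours. Condition on the history up to $t_0$ and assume $E_0$. By the local limit theorem, each site of a square meeting $B$ holds at time $t_1$ a label of $\cA$ of a given colour with probability at least $c_3>0$, where $c_3$ does not depend on $D$ once $m$ is large. Apply Lemma \ref{lem:lig} to the labels of the square, run backwards in time. It shows that the square fails to be good with probability at most $2e^{-c_3D^2}+C/D$. For a large constant $D$ we may therefore assume that the squares which are not good cover at most $\epsilon w/16$ sites of $B$.

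So with probability at least $c_1/2$, at least $\epsilon w/16$ labels of $\cB$ lie in good squares at time $t_1$. For $x\ne x'$ in the same square, let $E_{x,x'}$ be the following event: the square is silent, and at time $t_1$ the site $x$ holds a label of $\cA$ and the site $x'$ holds a label of $\cB$ of the same colour. We have shown that
\[
\sum_{x,x'}\bP(E_{x,x'})\ge c_1\epsilon w/32 .
\]
On $E_{x,x'}$, replace the silence by a fixed sequence of rings inside the square whose product is the transposition of $x$ and $x'$. This multiplies the probability by at least a constant $c(D)>0$. The two labels have the same colour, so $\eta$ is unchanged at integer times, and hence so is the walk. After the change, the label at $x$ takes over the trajectory of the label at $x'$. Its first reading after $t_1$ is therefore in block $i'$, and has age in $[w,m]$.

Different sites $x$ give different readings, and each $x$ is paired with at most $D^2$ sites $x'$. So the expected number of readings in the window with age in $[w,m]$ is at least $c(D)D^{-2}c_1\epsilon w/32$. Summing over the windows gives $c'n$.
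\end{proof}

\subsection{Proof of Theorem \ref{thm:clt}}
Let $B_n=\max\{\sqrt n,\ \max_{m\le n}s_m(n/m)^{1/3}\}$, so that $(n,B_n)$ is a scale. We claim that $\varrho(n,B_n)\to0$. Every subsequence has a further subsequence of one of three kinds.
\begin{itemize}
\item $B_n/\sqrt n\to\infty$. Then the first term in \eqref{eq:rho} tends to zero.
\item $B_n/\sqrt n$ is bounded and $\sqrt n|v_n|\to\infty$. Then the third term tends to zero.
\item Both are bounded. Then the second term tends to zero, by Lemma \ref{lem:range}.
\end{itemize}
So the errors in Theorem \ref{thm:main} and Corollary \ref{cor:add} are $o(1)$, $o(B_n)$ and $o(B_n^2)$, uniformly in $t+m\le n$.

Next we show that $B_n\le Cs_n$. If $B_n=\sqrt n$, this is \eqref{eq:lower}. Otherwise $B_n=s_m(n/m)^{1/3}$ for some $m\le n$, and $m$ is large when $n$ is large, because $B_n\ge\sqrt n$. Suppose $m\le n/2$. By maximality, $s_{2m}\le2^{1/3}s_m$ and $B_{2m}\le\max\{\sqrt{2m},2^{1/3}s_m\}\le Cs_m$. Corollary \ref{cor:add} then gives $s_{2m}^2=(2+o(1))s_m^2$, a contradiction. So $m>n/2$, and $s_n^2\ge s_m^2-o(B_n^2)\ge B_n^2/2$ for large $n$.

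By Corollary \ref{cor:add} and Lemma \ref{lem:add}, uniformly in $m\le n$,
\begin{equation}\label{eq:lin}
\bE Y_m=o(s_n),\qquad\Sigma_m=\frac mn\Sigma_n+o(s_n^2).
\end{equation}
In particular $s_n^2/n$ is slowly varying. Also $n|v_{2n}-v_n|=o(s_n)$, and $s_{2n}\le\frac32s_n$ for large $n$. Summing over dyadic times gives $n|v_n-v|=o(s_n)$. It therefore suffices to consider the processes $Y_{\lfloor nx\rfloor}/s_n$.

By Proposition \ref{prop:mom} with $p=8$ and Kolmogorov's criterion, their linear interpolations are tight in $C([0,1],\bR^2)$, and their squares are uniformly integrable. Take a limit point. By Theorem \ref{thm:main}, the projection of any increment on a direction $\ell$ with $\ell\cdot u>0$ is independent of the past. By symmetry and continuity of characteristic functions, the same holds in all directions. So the limit is a continuous process with independent increments, and hence Gaussian. By \eqref{eq:lin} it has mean zero and covariance $x\Sigma$ at time $x$. \qed

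\subsection{Some remarks on the variance}
By Theorems \ref{thm:bound} and \ref{thm:clt}, $s_n^2/n$ is slowly varying and lies between $c$ and $C(\log n)^{2K}$. If it tends to infinity, then $\Sigma=uu^T/|u|^2$, because the variance in the direction $e$ is of order $n$. We have not shown that $\Sigma_n/s_n^2$ always converges, nor that $\Sigma$ is invertible when $s_n^2/n$ is bounded.

The dimension enters through \eqref{eq:rev}. In the plane, a walker which spreads over a distance $b$ along $u$ makes $Cn$ readings in a region of area $b\sqrt n$. On the line it reads a positive fraction of the labels in its range, however fast it moves, and our argument gives nothing.

\section{Appendix: general tools}

\begin{lemma}[{\cite[Proposition VIII.1.7]{Li}}]\label{lem:lig}
Let $S_t$ be the set of sites at time $t$ of the labels which start in a finite set $S$. For every bounded $g\ge0$,
\[
\bE\prod_{x\in S_t}g(x)\le\prod_{x\in S}P_tg(x).
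\]
\end{lemma}

The functions $\chi_S=\prod_{x\in S}(\eta(x)-\rho)/\sqrt{\rho(1-\rho)}$, for finite $S$, form an orthonormal basis of $L^2(\nu)$. We write $\widehat V(S)=\nu(V\chi_S)$ and $w_l(V)=\sum_{|S|=l}\widehat V(S)^2$. The next statement is the hypercontractive estimate for low degrees, with exponent $4/3$.

\begin{lemma}[{\cite[Chapter 10]{OD}}]\label{lem:hyp}
There is $C=C(\rho)$, locally bounded in $\rho$, such that $\sum_{l\le k}w_l(V)\le C^k\|V\|_{4/3}^2$. If $0\le V\le1$, this is at most $C^k\nu(V)^{3/2}$.
\end{lemma}

The following is the inequality of Schramm and Steif \cite{SS}. We repeat their argument, since our function also depends on the auxiliary randomness.

\begin{lemma}\label{lem:SS}
Let $\eta\sim\nu$ and $\omega$ be independent. Suppose that $F(\eta,\omega)\in[0,1]$ is computed by an algorithm which knows $\omega$ and successively queries a finite set $J$ of coordinates of $\eta$. Then $V=\bE[F\mid\eta]$ satisfies $w_l(V)\le l\sup_x\bP(x\in J)$ for $l\ge1$.
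\end{lemma}

\begin{proof}
Let $g=\sum_{|S|=l}\widehat V(S)\chi_S$, and let $\mathcal G$ be generated by $\omega$, $J$ and $\eta|_J$. Given $\mathcal G$, the other coordinates are i.i.d., and the coefficients of $g$ on sets of size $l$ disjoint from $J$ are unchanged. So $\operatorname{Var}(g\mid\mathcal G)\ge\sum_{|S|=l,\,S\cap J=\emptyset}\widehat V(S)^2$. Hence
\[
\bE\big[\bE[g\mid\mathcal G]^2\big]\le\sum_{|S|=l}\widehat V(S)^2\,\bP(S\cap J\ne\emptyset)\le l\,w_l(V)\sup_x\bP(x\in J).
\]
Since $w_l(V)=\bE[F\,\bE[g\mid\mathcal G]]$, the claim follows from Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lem:add}
Let $0\le\vartheta<1$. Let $g$ map $\{0,\dots,n\}$ to a normed space, with $g(0)=0$ and $\|g(t+m)-g(t)-g(m)\|\le A((t+m)/n)^\vartheta$ whenever $t+m\le n$. Then $\|g(m)-mg(n)/n\|\le C_\vartheta A(m/n)^\vartheta$.
\end{lemma}

\begin{proof}
Subtracting a linear function, we may assume $g(n)=0$. Let $\bar g=\max\|g\|$. For $m\le n/2$ we have $\|g(m)\|\le(\bar g+A)/2$. For $m>n/2$ we have $\|g(m)\|\le\|g(n-m)\|+A$. Hence $\bar g\le3A$. Now choose $k$ with $2^km\in(n/2,n]$. Doubling $k$ times gives
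\[
\|g(m)\|\le2^{-k}\bar g+A\sum_{i=1}^k2^{-i}(2^im/n)^\vartheta\le C_\vartheta A(m/n)^\vartheta .\qedhere
\]
\end{proof}

\end{document}
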